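\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathcal F}\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}\newcommand{\MM}{\mathcal M}
\newcommand{\E}{\mathbb E}\newcommand{\eps}{\epsilon}
\newcommand{\Top}{\mathrm{Top}}\newcommand{\In}{\mathrm{In}}
\newcommand{\out}{\mathrm{out}}\newcommand{\err}{\mathrm{err}}

\begin{document}
\title{A Tight Polynomial-Time Approximation for\\ \textsc{Minimum-Norm $k$-Clustering}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study \textsc{Minimum-Norm $k$-Clustering}, in which $k$ facilities are opened so as to minimize a monotone symmetric norm of the vector of connection costs. It contains \textsc{$k$-Median}, \textsc{$k$-Supplier} and \textsc{Ordered $k$-Median}. The best published polynomial-time ratio is $408+\eps$, due to Chakrabarty and Swamy.

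We give a randomized polynomial-time $(3+\eps)$-approximation for every such norm, opening exactly $k$ facilities. The constant $3$ is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$. The algorithm uses the norm only to select from a polynomial-size list of solutions.

The main ingredient is an LP-rounding procedure that controls the number of distant clients at all scales at once. Whenever it opens more than $k$ facilities, it certifies that the fractional solution is within logarithmic error of a partition of the clients. The certificate yields either a cutting plane or enough information about an optimal solution to finish by sampling.
\end{abstract}

\section{Introduction}

A choice of $k$ centers in a metric space gives each client a connection cost, and a clustering objective turns these costs into one number. \textsc{$k$-Median} takes their sum. \textsc{$k$-Supplier} takes their maximum, and is called \textsc{$k$-Center} when facilities and clients coincide. \textsc{Ordered $k$-Median} interpolates between the two by applying non-increasing weights to the sorted costs. All these objectives are monotone symmetric norms.

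It is $\mathsf{NP}$-hard to approximate \textsc{$k$-Supplier} within a factor below $3$~\cite{HS}. In this paper we show that no monotone symmetric norm is harder. The difficulty is that a general norm has no separable proxy. One has to meet logarithmically many constraints simultaneously, some of median type and some of center type, without a single spare facility.

\paragraph{Related works for ordered and symmetric norms.}
Aouad and Segev~\cite{AS} gave an $O(\log n)$-approximation for \textsc{Ordered $k$-Median}. Byrka, Sornat and Spoerhase~\cite{BSS} obtained the first constant, $38+\eps$. Chakrabarty and Swamy obtained $18+\eps$~\cite{CS18} and then $5+\eps$~\cite{CS19}. The latter paper introduced the minimum-norm problem and gave a $(408+\eps)$-approximation for it. Pulyassary and Swamy~\cite{PS} recently found a faster constant-factor algorithm based on adaptive sampling. Dai, Li and Peng~\cite{DLP} reach $3+\eps$, even with capacities, in time that is fixed-parameter tractable in $k$.

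\paragraph{Approximation algorithms for specific norms.}
Particular norms admit ratios below $3$. For \textsc{$k$-Median} there is a $(2+\eps)$-approximation~\cite{CGLSS}, and a recent preprint gives $1+2/e+\eps$~\cite{OA2}. For fixed $p$, Byrka et al.~\cite{BGH} approximate the sum of $p$-th powers within $(3^p+1)/2+\eps$. Alamdari and Shmoys~\cite{AlS} gave a $(4,8)$-approximation for simultaneous bounds on the maximum and the sum.

\subsection{Our Results and Techniques}

Let $c(S)$ be the vector of connection costs of the $n$ clients to a set $S$ of facilities. Let $\Top_\ell$ denote the sum of the $\ell$ largest entries of a vector.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a randomized polynomial-time algorithm that outputs a list of sets of $k$ facilities with the following property. With probability at least $1-2^{-n}$, for every set $O$ of $k$ facilities the list contains a set $S$ with
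\[\Top_\ell(c(S))\le(3+\eps)\,\Top_\ell(c(O))\qquad\text{for all }\ell=1,\dots,n.\]
\end{theorem}

If non-negative vectors satisfy $\Top_\ell(u)\le\alpha\Top_\ell(v)$ for all $\ell$, then $f(u)\le\alpha f(v)$ for every monotone symmetric norm $f$ (see~\cite{HLP,PS}). Selecting the best member of the list therefore gives the following.

\begin{corollary}
\textsc{Minimum-Norm $k$-Clustering}, with the norm given by a value oracle, has a randomized polynomial-time $(3+\eps)$-approximation. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no constant ratio below $3$ is possible.
\end{corollary}

Moreover, any jointly feasible budgets on several such norms are met within a factor $3+\eps$ by one member of the list. The proof has three parts.

First, we round the natural LP deterministically, guided by a potential with one logarithmic barrier per distance scale. A step opens a facility and deletes nearby fractional ones, as in the iterative rounding of~\cite{BGH}. We find the step by a dual ascent in the style of Jain and Vazirani~\cite{JV}. The barriers cost $O(\log n)$ additional facilities in total.

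Second, we show that the rounding \emph{saves} facilities wherever fractional clusters overlap. If it ends with more than $k$ facilities, then the total overlap is $O(\log n)$. This certificate is our main technical contribution. We use it in a round-or-cut scheme, a method applied to $k$-center with covering constraints by Anegg et al.~\cite{AAKZ}.

Third, if an optimal solution agrees with the certificate, we recover a solution with $k$ facilities from $O(\log n)$ lucky random choices. Pairing an additive surplus with a recovery step goes back to Li and Svensson~\cite{LS}. A logarithmic surplus was handled for \textsc{$k$-Median} in~\cite{CGLSS,OA1}. Our recovery samples from small scales to large ones, as in~\cite{PS}, and ends with color coding~\cite{AYZ}.

\section{Definitions}

\begin{definition}
In \textsc{Minimum-Norm $k$-Clustering} we are given facilities $\F$, clients $\C$ with $|\C|=n\ge2$, a metric $c$ on $\F\cup\C$, an integer $1\le k\le|\F|$, and a norm $f$ that is monotone and invariant under permuting coordinates. Let $c_j(S)=\min_{i\in S}c_{ij}$. The goal is to find $S\subseteq\F$ with $|S|=k$ that minimizes $f(c(S))$.
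\end{definition}

Smaller sets can be padded, so we only require $|S|\le k$. We assume that $\eps\le1/100$ is rational and prove the ratio $3+O(\eps)$. The notation $O_\eps$ hides factors polynomial in $1/\eps$. We write $a^+=\max\{a,0\}$ and $y(V)=\sum_{i\in V}y_i$, and call $y(V)$ the \emph{mass} of $V$. Similarly, $x_j(V)=\sum_{i\in V}x_{ij}$ for $V\subseteq\F$ and $x_i(H)=\sum_{j\in H}x_{ij}$ for $H\subseteq\C$.

Throughout, $O$ is a fixed set of $k$ facilities and $o_j=c_j(O)$. Each client is \emph{served} by one nearest facility of $O$. Let $x^O$ be this assignment and $C_i$ the set of clients served by $i\in O$. A set $S$ is \emph{good} if $|S|\le k$ and $\Top_\ell(c(S))\le(3+O(\eps))\Top_\ell(o)$ for all $\ell$. Proofs omitted from the main text are in the appendix.

\section{Algorithmic Framework}\label{sec:frame}

\subsection{Guessing and LP-Relaxation}

If $o=0$, greedily opening facilities at distance zero gives a good set. Otherwise we guess $t_L=\max_jo_j$, where $L=1+\lceil\log_{1+\eps}(n/\eps)\rceil$. For each \emph{level} $s=1,\dots,L$ put $t_s=(1+\eps)^{s-L}t_L$.

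Let $\MM$ consist of the numbers $(1+\eps)^a/2\le6n/\eps$ with $a=0,1,\dots$. Let $N_s$ be the smallest element of $\MM$ that is at least $|\{j:o_j>t_s\}|$. Thus $2n\ge N_1\ge\dots\ge N_L=1/2$. There are $2^{O_\eps(\log n)}$ such monotone sequences, so we can guess this one, as in~\cite{AS,CS19}.

\begin{lemma}\label{lem:tails}
If $u\in\mathbb R_{\ge0}^{\C}$ satisfies $|\{j:u_j>t_s\}|\le(1+30\eps)N_s$ for all $s$, then $\Top_\ell(u)\le(1+O(\eps))\Top_\ell(o)$ for all $\ell$.
\end{lemma}

The solution $O$ lies in the polytope $P$ given by
\begin{gather*}
0\le x_{ij}\le y_i\le1,\qquad x_j(\F)=1,\qquad y(\F)\le k,\qquad x_{ij}=0\ \text{ if }c_{ij}>t_L,\\
\sum_{i,j:\,c_{ij}>t_s}x_{ij}\le N_s\qquad(s=1,\dots,L).
\end{gather*}

\subsection{Rounding, Recovery and Cutting}

For a non-empty set $H$ of clients define
\[Q_H(x)=\frac1{|H|}\sum_{i\in\F}\bigl(x_i(H)-x_i(\C\setminus H)\bigr)^+ .\]
This convex function is at most $1$ on $P$. It equals $1$ when the facilities serving $H$ serve nobody else. A \emph{cell family} is a family $\HH$ of disjoint non-empty client sets, called \emph{cells}. Put $Q_\HH=\sum_{H\in\HH}Q_H$.

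\begin{theorem}[Rounding]\label{thm:round}
There are a positive integer $\Delta=O_\eps(\log n)$ and a deterministic polynomial-time algorithm that, given $(x,y)\in P$, returns one of the following:
\begin{enumerate}[(i)]
\item a set $S$ with $|S|\le k$ and $|\{j:c_j(S)>(3+\eps)t_s\}|\le(1+7\eps)N_s$ for all $s$;
\item a cell family $\HH$ with $\bigl||\HH|-k\bigr|\le\Delta$ and $Q_\HH(x)\ge|\HH|-\Delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Recovery]\label{thm:rec}
Given a cell family with $\bigl||\HH|-k\bigr|\le\Delta$ and $Q_\HH(x^O)\ge|\HH|-2\Delta$, one can find a good set in polynomial time with probability $2^{-O_\eps(\log n)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every guess we run the ellipsoid method~\cite{GLS}. A query point outside $P$ is separated by a constraint of $P$. For a query $(x,y)\in P$ we apply Theorem~\ref{thm:round}. In case (i) we add $S$ to the list and stop. For the correct guess, $S$ is good by Lemma~\ref{lem:tails} applied to $c(S)/(3+\eps)$.

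In case (ii) we record $\HH$. Let $\Lambda$ be the linear function obtained from $Q_\HH$ by keeping the terms that are positive at $x$ and dropping the operation $(\cdot)^+$. Then $\Lambda\le Q_\HH$, with equality at $x$. We return the violated inequality $\Lambda\le|\HH|-2\Delta$.

All returned inequalities have encoding length polynomial in the input. So, if case (i) never occurs, the method stops after polynomially many queries, and the returned inequalities have no common solution. For the correct guess, $x^O$ must then violate one of the cuts. The corresponding family satisfies the hypothesis of Theorem~\ref{thm:rec}.

We run the recovery on every recorded family and list all outputs of size at most $k$. Polynomially many repetitions reduce the failure probability to $2^{-n-|\F|}$. A union bound over $O$ completes the proof.
\end{proof}

\section{Rounding with a Certificate}\label{sec:round}

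Fix $(x,y)\in P$ and remove from $\F$ the facilities with $x_i(\C)=0$. The numbers $x_{ij}$ and $y_i$ never change. Let $\gamma=1/100$ and $\nu=10^{-6}\eps$. Let $w$ be the least integer with $(1+\eps)^w\ge13/\eps$, and let $m_0=14w+5$. With $N_s=2n$ for $s\le0$, put
\[\bar v_s=1+\lceil\log_2(N_{s-w}/N_s)\rceil,\qquad\eta_s=\eps/\bar v_s,\qquad K_s=32m_0^2/\eta_s .\]
Telescoping gives $\sum_s\bar v_s\le2L+w\log_2(4n)$. Hence $\sum_sK_s=O_\eps(\log n)$.

\subsection{The Potential}

We maintain sets $S$ of \emph{open}, $A$ of \emph{alive}, and $U\subseteq A$ of \emph{unsettled} facilities. Initially $S=\emptyset$ and $U=A=\F$. \emph{Settling} a facility removes it from $U$. \emph{Deleting} it removes it from both $U$ and $A$. Sometimes we settle a set $V\subseteq U$ together and record it as a \emph{group}.

\paragraph{Links.}
Links measure how fractional clusters overlap. A \emph{link} from $i$ to $i'$ is a triple $(i,j,i')$ with $x_{ij}x_{i'j}>0$, where $i=i'$ is allowed. Its \emph{level} is the least $s$ with $c_{ij},c_{i'j}\le t_s$. Its \emph{weight} is $x_{ij}x_{i'j}/n_i$, where $n_i=x_i(\C)/y_i$. The links out of $i$ have total weight $y_i$. Those from $i$ to $i'$ have total weight at most $y_iy_{i'}$.

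Initially all links are \emph{active}. A link is deactivated at the latest when one of its ends leaves $U$. Let $\In(z)\subseteq U$ be the set of facilities with an active link to $z$.

A counter $\chi$ starts at $0$. Deactivating a link adds its weight to $\chi$, unless both ends belong to the group being recorded at that moment. Recording a group $V$ also adds $(y(V)-1)^+$.

\paragraph{Balls.}
A \emph{ball} of level $s$ is a pair $B=(j,s)$ with $j\in\C$. A facility within distance $(3+\eps)t_s$ of $j$ \emph{covers} $B$. Balls covered by $S$ are discarded, and from now on ``ball'' means one not yet discarded.

Let $x_B(i)=x_{ij}$ if $i\in A$ and $c_{ij}\le t_s$, and $x_B(i)=0$ otherwise. We identify $B$ with its set of \emph{members} $\{i:x_B(i)>0\}$ when convenient. The \emph{kernel} of $B$ consists of the members within distance $t_{s-w}$ of $j$, and is empty if $s\le w$. Put
\[\delta_B=1-x_B(A),\qquad\delta'_B=1-x_B(\text{kernel of }B)\ge\delta_B .\]
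Call $B$ \emph{ripe} if $\delta_B<x_B(U)/200$, and define
\[\psi_B=\min_{v\in\{0,\dots,\bar v_s\}}\bigl\{(1+\eta_sv)\delta_B+\eta_s2^{-v}\delta'_B\bigr\}+\eps\delta_B(1-\delta_B)+\eps\min\Bigl\{\delta_B,\frac{x_B(U)}{200}\Bigr\}.\]
The first minimum is attained at $v_B$, the largest $v\le\bar v_s$ with $2^v\delta_B\le\delta'_B$. Thus $\psi_B$ is a concave perturbation of $\delta_B$. The concavity of the first two terms will pay for the curvature of the barriers, and the last term will pay for settling.

Finally, let
\begin{gather*}
\Psi_s=\sum_{B\text{ of level }s}\psi_B+\eps\sum_{\substack{(i,j,i')\text{ active}\\\text{of level}>s}}x_{ij}x_{i'j},\qquad\sigma_s=(1+7\eps)N_s-\Psi_s,\\
\Phi_0=|S|+y(A)+\sum_sK_s\ln\frac{(1+7\eps)N_s}{\sigma_s},\qquad\Phi=\Phi_0+\nu\chi .
\end{gather*}

\begin{lemma}\label{lem:step}
Suppose that $A\ne\emptyset$ and all $\sigma_s>0$. In polynomial time we can perform an iteration that keeps all $\sigma_s$ positive, does not increase $\Phi$, and deactivates a link or shrinks $U$ or $A$.
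\end{lemma}

\begin{lemma}\label{lem:group}
Let $V\subseteq\F$, and let $\alpha$ be the total weight of all links from $V$ to $\F\setminus V$. If $\alpha<y(V)/4$, then $H=\{j:x_j(V)>1/2\}$ is non-empty, $y(V)\ge1-2\alpha$, and $Q_H(x)\ge1-8\alpha$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Initially, at level $s$ we have $\sum_B\delta_B\le N_s$ and $\sum_B\delta'_B\le N_{s-w}$. Taking $v=\bar v_s$ gives $\sum_B\psi_B\le(1+4\eps)N_s$. The links contribute at most $2\eps N_s$. So $\sigma_s\ge\eps N_s$ and $\Phi\le y(\F)+\Delta_0$, where $\Delta_0=\lceil\ln(2/\eps)\rceil\sum_sK_s$.

Apply Lemma~\ref{lem:step} until $A=\emptyset$. This takes polynomially many iterations. Every remaining ball then has $\psi_B\ge1$, so $S$ satisfies the distance bounds in (i). Moreover,
\[|S|+\nu\chi\le y(\F)+\Delta_0 .\]
If $|S|\le k$ we are done. Otherwise $\chi\le\Delta_0/\nu$ and $y(\F)\ge k-\Delta_0$.

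Every link not inside a group has been charged to $\chi$. Keep the groups that satisfy the hypothesis of Lemma~\ref{lem:group}. Their sets $H$ are disjoint and form a cell family $\HH$. The mass outside the kept groups is at most $4\chi$. Over the kept groups, $\sum_V|y(V)-1|\le2\chi$. Hence $\bigl||\HH|-k\bigr|\le6\chi+\Delta_0$ and $Q_\HH(x)\ge|\HH|-8\chi$. Take $\Delta=\lceil8\Delta_0/\nu\rceil$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:step}. All quantities refer to the start of the iteration.

\subsection{Prices and the Sweep}

Let $\mu_s=K_s/\sigma_s$, the derivative of $\Phi_0$ with respect to $\Psi_s$. Since $K\ln(1+a/K)\ge\min\{a,1\}/2$ for $K\ge1$ and $a\ge0$, we have the following.

\begin{observation}\label{obs:release}
Suppose that $S$ and $A$ are unchanged and each $\Psi_s$ drops by some $d_s\ge0$. If $\sum_s\mu_sd_s\ge a$ with $a\le1$, then $\Phi_0$ drops by at least $a/2$.
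\end{observation}

The \emph{price} of a ball $B$ of level $s$ is
\[\beta_B=\mu_s\bigl(1+\eta_s(v_B+1)+\eps(1-\tfrac32\delta_B)+\eps\cdot\mathbf 1[B\text{ is ripe}]\bigr)\in[\mu_s/2,\,2\mu_s].\]
For $i\in A$ let $\pi_i^{<s}=\sum_{B\text{ of level}<s}\beta_Bx_B(i)/y_i$. An active link of level $s$ out of $i$ is \emph{heavy} if $n_i\sum_{s'<s}\mu_{s'}\ge\gamma/4$. If it is not heavy, then
\begin{equation}\label{eq:light}
\pi_i^{<s}\le2n_i\sum_{s'<s}\mu_{s'}<\gamma/2 .
\end{equation}
A facility $z$ is \emph{popular} if the active links into it have total weight more than $4y_z$. When a non-popular facility $i$ leaves $U$, its links add at most $5y_i$ to $\chi$.

A level $s$ is \emph{crowded} if some point of $\F\cup\C$ has alive mass at least $2$ within distance $t_s$. The \emph{credit} of a non-empty ball $B$ of level $s$ is the total price of the balls $B'$ of level $s$ that meet $B$ and have $\delta_{B'}\ge\delta_B$. We call $B$ \emph{strong} if
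\[1-\max_{i\in B}\pi_i^{<s}\le\min\{1/2,\ \text{credit of }B\}.\]

If there is no heavy link and no popular facility, we run a \emph{sweep}. It increases a pair $(r,\theta)\in\{1,\dots,L\}\times[0,1]$ in lexicographic order. Put $\hat\beta_B=\beta_B$ below level $r$, $\hat\beta_B=\theta\beta_B$ at level $r$, and $\hat\beta_B=0$ above it. Let $\pi_i=\sum_B\hat\beta_Bx_B(i)/y_i$. The sweep stops as soon as one of these events holds, with ties broken in the order listed.
\begin{enumerate}[(a)]
\item Level $r$ is crowded.
\item Level $r$ has a strong ball.
\item Some $z\in A$ has $\pi_z=1$.
\item A ripe ball of level at most $r$ has a member $z$ with $\pi_z\ge3\gamma$.
\item The non-ripe balls contribute $\gamma$ to $\pi_i$ for some $i\in U$.
\item The ripe balls contribute $\gamma$ to $\pi_i$ for some $i\in A$.
\end{enumerate}
If no event occurs, we stop at $(L+1,0)$. Events (a) and (b) can only occur at $\theta=0$. The $\pi_i$ change continuously, so when the sweep stops,
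\begin{equation}\label{eq:inv}
\pi_i\le1\quad(i\in A),\qquad\pi_i\le2\gamma\quad(i\in U).
\end{equation}

\subsection{Moves}

A \emph{move} opens a facility $z$ and deletes two disjoint sets $W,W'\subseteq A$.
\begin{itemize}
\item The set $W$ has mass at most $m_0$ and lies within distance $2t_r$ of $z$. It is empty if no sweep was run. For $i\in W$, let $s(i)$ be the least level $s$ with $c_{zi}\le2t_s$.
\item The set $W'\subseteq\In(z)$ has mass at most $3$.
\end{itemize}
The move also specifies weights $0\le\omega_B\le\beta_B$, of total at most $1$, on balls that $z$ covers. Its \emph{gain} is
\[G=\sum_B\omega_B\delta_B+\sum_{i\in W}y_i\bigl(1-\pi_i^{<s(i)}\bigr)+(1-\gamma)y(W')-1 .\]
For $r=L+1$ we instead use moves that open nothing. These have $W'=\emptyset$, $\omega=0$ and $s(i)=L+1$, and the term $-1$ is omitted.

The gain is a first-order estimate of the drop in $\Phi_0$. The next lemma says that the second-order terms cost nothing. The one after it provides moves of bounded mass.

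\begin{lemma}\label{lem:move}
Suppose that no link is heavy. For any move we can find $Z\subseteq A\setminus(W\cup W')$, empty if $W=\emptyset$, with the following property. Performing the move and deleting $Z$ keeps all $\sigma_s$ positive and lowers $\Phi_0$ by at least $G+\sum_{i\in Z}y_i(1-\pi_i^{<r})$.
\end{lemma}

\begin{lemma}\label{lem:real}
Suppose that the sweep stops at a level $r\le L$. Let $z\in A$, and let $W_0\subseteq A$ have mass at most $3$ and lie within distance $2t_r$ of $z$. We can find a move that opens $z$, with $W\supseteq W_0$ and $W'=\emptyset$, such that
\[G\ge\pi_z-1+\sum_{i\in W_0}y_i(1-\pi_i)+\frac12\sum_{i\in W\setminus W_0}y_i(1-\pi_i).\]
If $\pi_z>0$, then $z\in W$.
\end{lemma}

By \eqref{eq:inv}, the term of a facility $i$ in $Z$ or in $W\setminus W_0$ is non-negative. For $i\in U$ it exceeds $5\nu y_i$, and so pays for the links at $i$. We may therefore ignore these facilities below.

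\subsection{Analysis of an Iteration}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
\emph{A heavy link.} Deactivate it. If its weight is $a\le1$, then $\sum_s\mu_sd_s\ge\eps\gamma a/4$. By Observation~\ref{obs:release}, $\Phi_0$ drops by at least $\eps\gamma a/8\ge\nu a$.

\medskip\noindent\emph{A popular facility, and no heavy link.} The popular facilities receive more than four times their mass in link weight, and send at most their mass. So some popular $z$ receives weight more than $3y_z$ from non-popular facilities. The non-popular part of $\In(z)$ thus has mass more than $3$. Choose $W'$ in it with mass in $[2,3]$, and put $W=\emptyset$ and $\omega=0$. The gain is at least $0.98$, while $\chi$ grows by at most $15$.

\medskip Otherwise we run the sweep.

\medskip\noindent\emph{No event.} Take $W=\{i\}$ for any $i\in A$ and open nothing. The gain $y_i(1-\pi_i)$ suffices by \eqref{eq:inv}.

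\medskip\noindent\emph{Events (a)--(d).} We use Lemma~\ref{lem:real}. It is enough to show that the gain, without the terms for $W\setminus W_0$, is at least $\frac\gamma2y(W_0\cap U)\ge5\nu\,y(W_0\cap U)$. For (c), take $W_0=\emptyset$. In the other cases $z$ is an element of $W_0$ with largest $\pi_z$. In (b) and (d), the ball $B$ has mass below $2$ because its level is not crowded.

For (a), take for $W_0$ alive facilities of mass in $[2,3]$ within distance $t_r$ of one point. Then $1-\pi_z\le\frac12\sum_{W_0}y_i(1-\pi_i)$. The other half of this sum suffices by \eqref{eq:inv}.

For (b), let $W_0$ be the strong ball $B$ and let $g=1-\pi_z\le1/2$. As $\theta=0$, the move constructed in Lemma~\ref{lem:real} puts weight at most $\pi_z$ on lower levels and none on level $r$. The facility $z$ covers all balls counted in the credit of $B$. Put additional weight $g$ on them, which adds at least $g\delta_B$ to the gain. We obtain at least
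\[\sum_{i\in B}y_i(1-\pi_i)-g(1-\delta_B)\ge\sum_{i\in B}y_i(\pi_z-\pi_i)\ge(\tfrac12-2\gamma)\,y(B\cap U).\]

For (d), let $W_0$ be the ripe ball $B$. Since $y(B)\ge1-\delta_B$ and $\delta_B<\frac\gamma2y(B\cap U)$, we obtain at least
\[-\delta_B+\sum_{i\in B}y_i(\pi_z-\pi_i)\ge-\delta_B+\gamma\,y(B\cap U)\ge\tfrac\gamma2\,y(B\cap U).\]

\medskip\noindent\emph{Event (e).} Settle $i$. For each non-ripe ball, $\psi_B$ drops by $\eps x_B(i)/200$. So $\sum_s\mu_sd_s\ge\eps\gamma y_i/400$, and $\Phi_0$ drops by at least $\eps\gamma y_i/800\ge5\nu y_i$.

\medskip\noindent\emph{Event (f).} This is where groups are formed. For $z\in A$ let
\[\Gamma(z)=\In(z)\cup\{i\in A:c_{zi}\le2t_r,\ \pi_i\le3\gamma\}.\]
A move opening $z$ can delete any element of $\Gamma(z)$: through $W$ if it is within distance $2t_r$, and through $W'$ otherwise. This gains at least $0.97$ per unit of mass. If some $\Gamma(z)$ has mass at least $1.1$, we open $z$ and delete a part of mass in $[1.1,2.1]$. The gain exceeds $0.06$, which suffices. So assume $y(\Gamma(z))<1.1$ for all $z$.

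Let $i_0$ trigger the event. Draw a ripe ball $B$ with probability $\hat\beta_Bx_B(i_0)/(\gamma y_{i_0})$, which is at most $\hat\beta_B/\gamma$. Since (d) fails, $B\subseteq\Gamma(z)$ for every $z\in B$. Define
\begin{gather*}
p_i=\E\,x_B(i),\qquad V=\{i\in U:p_i\ge y_i/2\},\qquad D=\E\,\delta_B,\qquad Y=\E\,x_B(U\setminus V),\\
\out(B,z)=\sum_{i\in\Gamma(z)}(y_i-x_B(i)),\qquad X=\E\sum_zx_B(z)\,\out(B,z).
\end{gather*}
We settle $V$, and record it as a group if it is non-empty. We claim that $Y\le2.5X$ and that this raises $\chi$ by at most $17X$.

Let $B'$ be an independent copy of $B$. Both lie in $\Gamma(i_0)$ and have $\delta<1/200$, so $x_B(B')\ge0.8$. For $z\in B'$ we have $B'\subseteq\Gamma(z)$. Therefore
\[X\ge0.8\,\E\sum_i\frac{x_{B'}(i)}{y_i}\bigl(y_i-x_B(i)\bigr)=0.8\sum_ip_i(1-p_i/y_i).\]
This gives $Y\le2.5X$ and $y(V)-1\le\sum_{i\in V}(y_i-p_i)\le2.5X$.

Each $z\in V$ has $\pi_z\ge\gamma p_z/y_z\ge\gamma/2$. By \eqref{eq:light}, all active links out of $z$ have level at most $r$. So every facility joined to $z$ by an active link, in either direction, lies in $\Gamma(z)$. The active links between $V$ and $U\setminus V$ thus have weight at most $2J$, where
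\[J=\sum_{z\in V}y_z\,y\bigl(\Gamma(z)\cap(U\setminus V)\bigr).\]
Restricting the definition of $X$ to $z\in V$ and $i\in U\setminus V$ gives $X\ge J/2-Y$. Hence $2J\le14X$, and the claim follows.

If $X<4D$, we do nothing else. Here $V\ne\emptyset$, since otherwise ripeness gives $Y>200D$. The last terms of the $\psi_B$ drop, and
\[\sum_s\mu_sd_s\ge\frac{\eps\gamma}2\Bigl(D-\frac Y{200}\Bigr)\ge\frac{\eps\gamma D}4 .\]
So $\Phi_0$ drops by at least $\eps\gamma D/8\ge17\nu X$.

If $X\ge4D$, we also make a move. Settling $V$ at the same time only lowers the $\Psi_s$, so Lemma~\ref{lem:move} still applies. For $z\in B$, apply Lemma~\ref{lem:real} with $W_0$ the part of $\Gamma(z)$ within distance $2t_r$, and let $W'$ be the rest of $\Gamma(z)$. The deleted facilities of $\Gamma(z)$ in $U\setminus V$ have mass at most $\out(B,z)+x_B(U\setminus V)$. After paying for their links, we are left with at least
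\[G(B,z)=\pi_z-1+\sum_ix_B(i)(1-\pi_i)+0.9\,\out(B,z)-5\nu\,x_B(U\setminus V).\]
Summed over $z$ with coefficients $x_B(z)$, the first three terms give $-\delta_B\sum_ix_B(i)(1-\pi_i)\ge-\delta_B$. Hence
\[\E\sum_zx_B(z)G(B,z)\ge-D+0.9X-5\nu Y\ge X/2 .\]
The coefficients have total in $(0,1]$, so some pair has $G(B,z)\ge X/2\ge17\nu X$. We perform its move.

All choices above compare polynomially many rational numbers of polynomial size.
\end{proof}

\section{Recovering a Solution with $k$ Facilities}\label{sec:rec}

We now prove Theorem~\ref{thm:rec}. The algorithm opens one facility per cell and samples a few more. It then replaces some of these by fewer facilities, at a cost that imitates a part of the cost of $O$.

\subsection{The Algorithm}

For $M\in\MM$, let $\tau(M)$ be the smallest $t_s$ with $N_s\le M$. This function is non-increasing, and at most $M$ clients have $o_j>\tau(M)$. Two clients are \emph{$\rho$-adjacent} if some facility is within distance $\rho$ of both. The \emph{class} of a cell $H$ is $\lceil\log_2|H|\rceil$.

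The algorithm creates \emph{anchors}. Each has a pivot client, a radius, and a facility within that radius of the pivot. Each client is eventually attached to one anchor. If a step is impossible, the run is abandoned.

\paragraph{Step 1: cells.}
Choose a uniformly random pivot $j_H$ in every cell $H$. Choose a uniformly random non-decreasing map $\kappa\mapsto M(\kappa)$ from $\{0,\dots,\lceil\log_2n\rceil\}$ to $\MM$. For $H$ of class $\kappa$, put $M_H=M(\kappa)$ and $\rho_H=\tau(M_H)$.

The \emph{core} of $H$ consists of its clients that are $\rho_H$-adjacent to $j_H$. Discard $H$ if its core has fewer than $(1-2\eps)|H|$ clients. Otherwise $H$ becomes an anchor of radius $\rho_H$, and its core is attached to it \emph{at radius} $\rho_H$. Its facility $i_H$ is chosen within distance $\rho_H$ of $j_H$ so as to minimize the sum of the $\lceil(1-\eps)|H|\rceil$ smallest distances to clients of $H$.

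\paragraph{Step 2: sampling.}
Let $T$ be the current set of unattached clients. Run a phase for each $M\in\MM$ in decreasing order. In phase $M$, an anchor \emph{collects} by attaching, at radius $\tau(M)$, all clients of $T$ that are $\tau(M)$-adjacent to its pivot.
\begin{enumerate}[(1)]
\item All earlier samples and all non-discarded cells with $M_H>M$ collect, one after another.
\item While a fair coin shows heads, draw a uniformly random client of $T$. It becomes the pivot of a new anchor, called a \emph{sample}, with radius $\tau(M)$ and any facility within that radius. The sample collects at once.
\end{enumerate}
There is one exception. The first time that a cell $H$ would exceed a total of $\eps|H|$ collected clients, it tosses a fair coin. It then either \emph{continues} without restriction, or \emph{quits} and collects neither this batch nor any later one.

\paragraph{Step 3: replacement.}
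Choose a uniformly random multiset of at most $O_\eps(\log n)$ \emph{slots}. A slot is either \emph{blank} or a pair $(b,\lambda)$. A pair is allowed if, for some class $\kappa$, the number $b$ is a power of $1+\eps$ in $[2^{\kappa-1},2^{\kappa+1}]$ and $\lambda=\tau(M)$ for some $M\in\MM\cap[2^{\kappa-2},M(\kappa)]$.

A \emph{plan} assigns to every slot a distinct anchor and a facility $z$, subject to these rules.
\begin{itemize}
\item A blank slot gets a sample, and $z$ lies within the sample's radius of its pivot.
\item A slot $(b,\lambda)$ gets a cell $H$ with at most $b$ attached clients, and $\max\{\rho_H,c_{zj_H}\}\le\lambda$.
\end{itemize}
If there are $d$ slots, color the anchors uniformly at random with $d$ colors. Among the plans whose anchors have distinct colors, find one with the fewest distinct facilities. This takes $4^d$ times polynomial time by dynamic programming. The state consists of the used colors, the used slots and the last facility, and each change of facility costs one.

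The output $S$ consists of the facilities of the plan and those of the anchors not used by it.

\subsection{The Lucky Run}

We describe choices that together have probability $2^{-O_\eps(\log n)}$. In this subsection, \emph{few} means $O_\eps(\log n)$.

Say that $i\in O$ \emph{votes} for $H$ if $|C_i\cap H|>|C_i\setminus H|$. Each facility votes at most once. Since $\sum_H(1-Q_H(x^O))\le2\Delta$, at most $2\Delta$ cells have no vote. Hence at most $3\Delta$ cells have several. If $H$ has a single voter $i^*_H$, then
\[\err(H):=|C_{i^*_H}\triangle H|/|H|=1-Q_H(x^O).\]
Call $H$ \emph{matched} to $i^*_H$ if in addition $\err(H)\le\eps$. Few cells and few facilities of $O$ are unmatched.

Let $q_H$ be the $\lceil2\eps|H|\rceil$-th smallest value of $o_j$ on $H$. Fewer than $2\eps|H|$ clients of $H$ have $o_j<q_H$. Consequently,
\begin{equation}\label{eq:far}
\sum_{H:\,q_H>\tau(M)}|H|\le2M\qquad(M\in\MM).
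\end{equation}

\paragraph{Choices in Step 1.}
We first require $o_{j_H}\le q_H$ for each of the few unmatched cells. Each such event has probability at least $2\eps$. Call a cell \emph{surplus} if it is unmatched, or if it is matched to a facility serving the pivot of an unmatched cell. Call it \emph{regular} otherwise. Put $e_H=1$ for surplus cells and $e_H=\err(H)$ for regular cells. Then $\sum_He_H=O_\eps(\log n)$.

Next, we require $M(\kappa)$ to be the least element of $\MM$ with
\[\eps M(\kappa)\ge2^\kappa+\sum_{H\text{ of class}\le\kappa}e_H|H| .\]
The right side is at most $3n$, so this element exists. There are $2^{O_\eps(\log n)}$ maps to choose from. The definition and a geometric sum give
\begin{equation}\label{eq:classes}
\sum_{H:\,M_H\le M}e_H|H|\le\eps M\quad(M\in\MM),\qquad\sum_\kappa\frac{M(\kappa)}{2^\kappa}=O_\eps(\log n).
\end{equation}

Finally, for every matched cell we require
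\begin{equation}\label{eq:pivot}
j_H\in C_{i^*_H}\qquad\text{and}\qquad o_{j_H}\le\max\{\rho_H,q_H\}.
\end{equation}
Let $\varphi_H$ be the fraction of clients of $H$ with $o_j>\rho_H$. By \eqref{eq:classes}, $\sum_H\varphi_H\le\sum_\kappa M(\kappa)/2^{\kappa-1}=O_\eps(\log n)$. The conditions \eqref{eq:pivot} fail independently, with probabilities $p_H\le\min\{1-\eps,\ \err(H)+\varphi_H\}$. As $1-p_H\ge e^{-p_H/\eps}$, they all hold with probability $2^{-O_\eps(\log n)}$.

A matched cell with $\varphi_H\le\eps$ has $q_H\le\rho_H$. Its core contains every $j\in H\cap C_{i^*_H}$ with $o_j\le\rho_H$, so it is not discarded. Thus few cells are discarded, and we ignore them from now on. A facility of $O$ that is not matched to a remaining regular cell is \emph{exceptional}. There are few exceptional facilities.

\paragraph{Choices in Step 2.}
We require that regular cells continue and surplus cells quit whenever they toss their coin. Consider phase $M$ and write $\tau=\tau(M)$. We claim that after part (1), at most $7\eps M$ clients $j\in T$ have $o_j\le\tau$ and are served by a non-exceptional facility $i^*_H$. There are three cases.
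\begin{itemize}
\item If $q_H>\tau$, then $H$ accounts for at most $3\eps|H|$ such clients. By \eqref{eq:far}, the total is at most $6\eps M$.
\item If $q_H\le\tau$ and $M_H>M$, then $j$ is $\tau$-adjacent to $j_H$ by \eqref{eq:pivot}. So it has been attached.
\item If $q_H\le\tau$ and $M_H\le M$, then $j$ is $\rho_H$-adjacent to $j_H$. It is not in the core, so $j\in C_{i^*_H}\setminus H$. By \eqref{eq:classes}, the total is at most $\eps M$.
\end{itemize}

Call $j\in T$ \emph{useful} if $o_j\le\tau$ and $j$ is served by an exceptional facility. We require that sampling goes on exactly as long as at least $\eps M$ clients are useful, and that every sample is useful. At most $(1+7\eps)M$ clients of $T$ are not useful, so each draw succeeds with probability at least $\eps/2$.

A sample served by $i\in O$ collects, in this and each later phase, all remaining clients of $C_i$ within the current radius of $i$. So the samples are served by distinct exceptional facilities, and they are few. After phase $M$,
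\begin{equation}\label{eq:T}
|\{j\in T:o_j\le\tau(M)\}|\le8\eps M,\qquad|T|\le(1+8\eps)M .
\end{equation}
In particular, $T$ is empty after the last phase $M=1/2$.

A regular cell that tosses its coin collects more than $\eps|H|$ of the at most $2M_H$ clients left after phase $M_H$. By \eqref{eq:classes}, there are few such cells. Step 2 therefore needs only few lucky events, each of probability at least $\eps/2$.

\paragraph{Choices in Step 3.}
Let $O'$ be the set of facilities of $O$ that serve pivots of surplus cells. They are all exceptional. We require one blank slot for each sample served by $O'$, and one slot $(b_H,\lambda_H)$ for each surplus cell $H$. Here $b_H$ is $(1+\eps)|H|$ rounded up to a power of $1+\eps$, and $\lambda_H$ is the least value of $\tau$ that is at least $\max\{\rho_H,q_H\}$.

This slot is allowed. Indeed, $\lambda_H=\tau(M)$ for the largest $M\le M_H$ with $\tau(M)\ge q_H$. If $M<M_H$, then $\tau((1+\eps)M)<q_H$, and so $(1+\eps)M\ge(1-2\eps)|H|$. In either case $M\ge2^{\kappa-2}$, where $\kappa$ is the class of $H$.

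By \eqref{eq:classes}, few pairs are allowed. So there are $2^{O_\eps(\log n)}$ multisets of slots. Give each slot its own anchor and the facility of $O'$ serving that anchor's pivot. This is a plan, because a surplus cell has at most $(1+\eps)|H|$ attached clients and $o_{j_H}\le\lambda_H$. We require its anchors to get distinct colors, which has probability at least $e^{-d}$.

The output of this plan has size at most $k$, since the regular cells, the unused samples and $O'$ correspond to distinct facilities of $O$. All plans use the same number of anchors. Hence the plan found by the algorithm also gives $|S|\le k$.

\subsection{Analysis of the Cost}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
It remains to bound $c(S)$ in the lucky run. Let $\tau_j$ be the radius at which $j$ was attached. It is at least the radius of its anchor. Put $u_j=\max\{\tau_j,\lambda\}$ if this anchor fills a slot $(b,\lambda)$, and $u_j=\tau_j$ otherwise. The client is within $2\tau_j$ of the pivot, and the pivot is within $u_j$ of $S$. So $c_j(S)\le3u_j$.

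Call a regular cell \emph{plain} if $q_H\le\rho_H$ and the plan does not use it. For a plain cell, let $G_H=H\cap C_{i^*_H}$ and redefine $u_j=o_j$ on $G_H$. By \eqref{eq:pivot}, $i^*_H$ was a candidate for $i_H$. So the $\lceil(1-\eps)|H|\rceil$ clients of $H$ nearest to $i_H$ have total distance at most $\sum_{j\in G_H}o_j$ from it. At least $(1-2\eps)|H|$ of them lie in $G_H$. Averaging the triangle inequality over these gives
\[c_{i_Hi^*_H}\le\frac2{1-2\eps}\cdot\frac1{|G_H|}\sum_{j\in G_H}o_j .\]
Let $\bar u$ arise from $u$ by averaging within each such $G_H$. Then $c(S)\le(u+2\bar u)/(1-2\eps)$ coordinatewise. Averaging does not increase $\Top_\ell$, so $\Top_\ell(c(S))\le3\Top_\ell(u)/(1-2\eps)$.

We now show that $u$ satisfies the hypothesis of Lemma~\ref{lem:tails}. Let $M=N_s$ and $\tau=\tau(M)\le t_s$. Note that $\rho_H>\tau$ implies $M_H<M$. Let $\Pi\le M$ be the number of clients with $o_j>\tau$ in cores of surplus cells.

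A slot has $\lambda_H>\tau$ only if $\rho_H>\tau$ or $q_H>\tau$. Surplus cells of the first kind have total size at most $\eps M$, by \eqref{eq:classes}. One of the second kind contributes at least $(1-4\eps)|H|$ to $\Pi$. So, whichever cells fill these slots, the number of clients attached to them is at most
\[(1+\eps)^2\Bigl(\eps M+\frac\Pi{1-4\eps}\Bigr)\le\Pi+9\eps M .\]
Every other client with $u_j>\tau$ is of one of four kinds.
\begin{itemize}
\item It has $o_j>\tau$ and is in no surplus core. There are at most $M-\Pi$ of these.
\item It is in the core of a surplus cell. Then $\rho_H>\tau$, so there are at most $\eps M$ of these.
\item It has $o_j\le\tau$ and is in no core. Then it was still in $T$ after phase $M$. By \eqref{eq:T}, there are at most $8\eps M$ of these.
\item It has $o_j\le\tau$ and is in the core of a regular cell $H$. Then $\rho_H>\tau$, so $H$ fills no slot. If $H$ is plain, then $j\in H\setminus G_H$, and \eqref{eq:classes} bounds the number of such clients by $\eps M$. Otherwise $q_H>\tau$, and \eqref{eq:far} bounds it by $4\eps M$.
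\end{itemize}
In total, at most $(1+23\eps)N_s$ clients have $u_j>t_s$. By Lemma~\ref{lem:tails}, $S$ is good.
\end{proof}

\section{Concluding Remarks and Open Questions}

The approximation threshold of \textsc{Minimum-Norm $k$-Clustering} for randomized polynomial time is $3$, unless $\mathsf{NP}\subseteq\mathsf{BPP}$. Only the recovery uses randomness, and we do not know how to remove it. When $\F=\C$, the lower bound inherited from \textsc{$k$-Center} is only $2$, and we leave the threshold for that case open.

\appendix
\section{Missing Proofs for Section~\ref{sec:frame}}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
Write $n_u(t)=|\{j:u_j>t\}|$, so that $\Top_\ell(u)=\int_0^\infty\min\{\ell,n_u(t)\}\,dt$. If $n_o(t_s)=0$, then $n_u(t_s)\le(1+30\eps)/2<1$. Otherwise $N_s\le(1+\eps)n_o(t_s)$. Hence $n_u(t)\le(1+O(\eps))\,n_o(t/(1+\eps))$ for all $t\ge t_1$. Integrate this bound. The interval $[0,t_1]$ contributes at most $nt_1\le\eps t_L\le\eps\Top_\ell(o)$.
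\end{proof}

\section{Missing Proofs for Section~\ref{sec:round}}

\begin{proof}[Proof of Lemma~\ref{lem:group}]
For $i\in V$ let $a_i=\sum_jx_{ij}(1-x_j(V))/x_i(\C)$. Then $\alpha=\sum_{i\in V}y_ia_i$. If $H$ were empty, every $a_i$ would be at least $1/2$, contrary to the hypothesis. Also $a_i\ge1-y(V)$. This gives $y(V)>3/4$ and $1-y(V)\le\alpha/y(V)\le2\alpha$.

Put $u_i=x_i(H)\le y_i|H|$, $u'_i=x_i(\C\setminus H)$ and $b_i=\sum_{j\in H}x_{ij}(1-x_j(V))$. Since $x_j(V)>1/2$ on $H$,
\[|H|-\sum_{i\in V}u_i=\sum_{j\in H}(1-x_j(V))\le2\sum_{i\in V}b_i .\]
Using $(u_i-u'_i)^+=u_i-\min\{u_i,u'_i\}$, we get
\[|H|\,(1-Q_H(x))\le\sum_{i\in V}\bigl(2b_i+\min\{u_i,u'_i\}\bigr).\]
We have $2b_i\le u_i$ and $2b_i+u'_i\le2a_i(u_i+u'_i)$. If $u'_i\le u_i$, the term of $i$ is at most $4a_iu_i$. Otherwise $a_i>1/4$, and the term is at most $2u_i\le8a_iu_i$. The sum is therefore at most $8\alpha|H|$.
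\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
\emph{Change of one ball.} Let $B$ have level $s$. If $z$ covers $B$, then $\psi_B$ leaves $\Psi_s$. As $2^{-v_B}\delta'_B\ge\delta_B$,
\[\mu_s\psi_B\ge\beta_B\delta_B+\tfrac\eps2\mu_s\delta_B^2\ge\omega_B\delta_B+\tfrac\eps4\omega_B\delta_B^2 .\]
Let $D_s=\sum_{B\text{ of level }s}\omega_B\delta_B\le1$. By Cauchy--Schwarz, the covered balls lower $\mu_s\Psi_s$ by at least $D_s+\eps D_s^2/4$, with $\mu_s$ held fixed.

Suppose that $B$ survives and $x_B(A)$ drops by $e$, of which $e'$ is in the kernel. Evaluate each minimum in $\psi_B$ at its old minimizer. Then $\mu_s\psi_B$ grows by at most $\beta_Be-\mu_sm_B$, where
\[m_B=\eta_s\bigl(e-2^{-v_B}e'\bigr)+\eps e(\delta_B/2+e).\]
This \emph{margin} lies in $[0,2\eps e]$ and can only increase when more is deleted.

\medskip\noindent\emph{The additional deletion.} Call a kernel \emph{thick} if its ball has level below $r$ and $\delta'_B\le1/2$. A \emph{clump} is the union of a connected component of the intersection graph of the thick kernels. Each thick kernel lies within $\rho=t_{r-1-w}$ of its client, and $13\rho\le\eps t_{r-1}$.

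A shortest path on seven kernels would contain four disjoint ones. These would have mass at least $2$ within distance $13\rho$ of one client, but level $r-1$ is not crowded. So every clump has diameter at most $12\rho$, and hence mass below $2$.

Select at most one clump, choosing $Z^*$ with probability $y(Z^*\cap W)/m_0$. Let $R$ be the union of $W$ and the selected clump, and let $Z=R\setminus(W\cup W')$. If $W=\emptyset$, simply take $R=\emptyset$. For $r\le L$, all of $R$ is within $(2+\eps)t_r$ of $z$. Thus a surviving ball that meets $R$ has level below $r$. This is trivially true for $r=L+1$.

We claim that every surviving ball satisfies
\begin{equation}\label{eq:margin}
\E\,m_B\ge\frac{\eta_s}{8m_0}\,\E\,x_B(R).
\end{equation}
We may assume $s<r$ and count only the deletions in $R$. First let $\delta'_B>1/2$. If $\delta_B\le1/4$, then $v_B\ge1$ and $m_B\ge\eta_se/2$. Otherwise $m_B\ge\eps e/8$.

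Now let the kernel be thick, and let $p$ be the probability that its clump is selected. The set $W$ accounts for at most $m_0p$ of $e'$, so $\E\,e'\le(m_0+1)p$. If the clump is selected, then $e'\ge1/2$. Hence $\E\,e'^2\ge p/4\ge\E\,e'/(8m_0)$. Since $m_B\ge\eta_s(e-e')+\eps e'^2$, the claim follows.

\medskip\noindent\emph{Change of the barriers.} With sums over the surviving balls of level $s$, put
\[E_s=\sum_B\beta_Bx_B(R\cup W'),\qquad E'_s=\sum_B\beta_Bx_B(W'),\qquad a_s=E_s-\sum_B\mu_sm_B-D_s-\frac\eps4D_s^2 .\]
The increase of $\Psi_s$ is at most $a_s/\mu_s$. A facility $i\in W$ contributes at most $y_i\pi_i^{<s(i)}$ to $\sum_sE_s$, and $i\in Z$ contributes at most $y_i\pi_i^{<r}$. If $i\in W'$ has an active link of level $s$ to $z$, then $z$ covers all balls of level at least $s$ that contain $i$. By \eqref{eq:light}, such an $i$ contributes at most $\gamma y_i/2$ to each of $\sum_sE_s$ and $\sum_sE'_s$.

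In particular, $a_s\le E_s\le m_0+5\le2m_0\le K_s/2$. So $\sigma_s$ stays positive, and the barrier of level $s$ grows by at most $-K_s\ln(1-a_s/K_s)\le a_s+a_s^2/K_s$. By the choice of $K_s$,
\[\frac{a_s^2}{K_s}\le\frac{2m_0E_s+4D_s^2}{K_s}\le\frac{\eta_s}{8m_0}\sum_B\mu_sx_B(R)+E'_s+\frac\eps4D_s^2 .\]
With \eqref{eq:margin}, this gives $\E[a_s+a_s^2/K_s]\le\E[E_s+E'_s]-D_s$. Add the change of $|S|+y(A)$ and use the contributions listed above. The resulting upper bound on the change of $\Phi_0$, plus $\sum_{i\in Z}y_i(1-\pi_i^{<r})$, has expectation at most $-G$. It is an explicit rational number for each outcome, so we try all outcomes and take the best.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Let $r'=r$ if $\theta>0$, and $r'=r-1$ otherwise. No level up to $r'$ is crowded or has a strong ball. For each ball $B\ni z$ of level at most $r'$, put $\omega_B=\hat\beta_Bx_B(z)/y_z$. These weights sum to $\pi_z$. We start from $W=W_0$ and \emph{include} some of these balls, adding their members to $W$. The move uses only the weights of the included balls.

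Process the levels $s=r',r'-1,\dots,r'-w+1$ in this order. At level $s$, include balls in non-decreasing order of $\delta_B$. Stop when none is left or the set $F_s$ of newly added facilities has mass at least $12$. Let $\xi_s$ be the weight of the balls left out. Each ball has mass below $2$, so $y(F_s)\le14$. Finally, include all balls of lower levels. Their members lie within $t_{r'}$ of $z$ and so have mass below $2$. Thus $y(W)\le m_0$.

For $i\in W$, let $h_i^s=\sum\omega_Bx_B(i)/y_i$, summed over the included balls of level $s$. Define the \emph{slack}
\[g_i=1-\pi_i^{<s(i)}-\sum_sh_i^s .\]
Every included ball containing $i$ has level at least $s(i)$, so $g_i\ge1-\pi_i\ge0$. Since $\sum_{i,s}y_ih_i^s=\sum_{B\text{ included}}\omega_B(1-\delta_B)$,
\[G=\pi_z-\sum_s\xi_s-1+\sum_{i\in W}y_ig_i .\]
The sets $F_s$ are disjoint from each other and from $W_0$. So it suffices to show that $\sum_{i\in F_s}y_ig_i\ge2\xi_s$ whenever $\xi_s>0$.

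Let $i\in F_s$, and let $B$ be the ball that added $i$. No included ball of higher level contains $i$, so $g_i\ge1-\pi_i^{<s}-h_i^s$. The ball $B$ and all later balls in the order at level $s$ contain $z$ and have $\delta\ge\delta_B$. The credit of $B$ is therefore at least $h_i^s+\xi_s$. As $B$ is not strong,
\[g_i\ge\min\{1/2-h_i^s,\ \xi_s\}.\]
Since $\sum_iy_ih_i^s\le1$, the facilities with $h_i^s>1/4$ have mass at most $4$. The rest of $F_s$ has mass at least $8$ and slack at least $\min\{1/4,\xi_s\}\ge\xi_s/4$. This completes the proof.
\end{proof}

\end{document}
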